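\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{notations}[thm]{Notations}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Rot}{\mathcal{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Cu}{\mathcal{C}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\Bi}{\operatorname{Bi}}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}

\begin{document}

\title{Non dispersive wave packets and geometric instability up to $H^{1/2}$
for nonlinear Schr\"odinger equations on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

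\section{Introduction}

Let $(M,g)$ be a smooth compact Riemannian surface without boundary, let $\Delta$ be its
Laplace--Beltrami operator, and set $\|f\|_{H^\sigma}=\|(1-\Delta)^{\sigma/2}f\|_{L^2}$.
We ask how large $\sigma$ can be if the geometry of $M$ is to make the Cauchy problem
\begin{equation}\label{nls}
\left\{
\begin{array}{l}
i\partial_tu+\Delta u=\eps|u|^2u,\quad \eps=\pm1,\\
u(0)=u_0\in H^\sigma(M)
\end{array}\right.
\end{equation}
unstable. We use the notion of instability of L.~Thomann \cite{Th}.

\begin{defi}\label{definstab}
The problem \eqref{nls} is unstable near $0$ in $H^\sigma$ if, for every $C>0$, one can find
$t_n\to0$ and smooth solutions $u_{1,n},u_{2,n}$ on $[0,t_n]$, with data of $H^\sigma$ norm at
most $C$, such that
$$\|(u_{1,n}-u_{2,n})(0)\|_{H^\sigma}\to0,\qquad
\limsup\|(u_{1,n}-u_{2,n})(t_n)\|_{H^\sigma}\geq C/2 .$$
\end{defi}

\noindent Such a behaviour excludes the following property.

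\begin{defi}
The problem \eqref{nls} is uniformly well posed in $H^\sigma$ if each ball of $H^\sigma$ admits a
time $T>0$ for which the flow, restricted to the smooth data in this ball, is uniformly continuous
from $H^\sigma$ to $C([-T,T];H^\sigma)$.
\end{defi}

N.~Burq, P.~G\'erard and N.~Tzvetkov \cite{BGT2} proved that \eqref{nls} is uniformly well posed
for $\sigma>\frac12$ on every compact surface. Our main result is that the exponent $\frac12$
cannot be lowered. By a flat cylinder we mean an open set isometric to the product of an interval
and a circle. Every compact surface carries metrics which contain one.

\begin{thm}\label{thminstab}
Assume that $(M,g_0)$ contains a flat cylinder $\mathcal U$. Then every $C^\infty$ neighbourhood
of $g_0$ contains a smooth metric $g$, equal to $g_0$ outside $\mathcal U$, for which \eqref{nls}
is unstable near $0$ in $H^\sigma$ for both signs $\eps$ and all
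$$0<\sigma<\tfrac12 .$$
\end{thm}

The result of \cite{BGT2} rests on the Strichartz estimates
\begin{equation}\label{stri}
\|\e^{it\Delta}f\|_{L^p([0,1];L^q(M))}\leq C\|f\|_{H^s(M)},\qquad
\frac2p+\frac dq=\frac d2,\quad 2\leq p<\infty,\quad q<\infty,
\end{equation}
which hold with $s=\frac1p$ on every compact manifold of dimension $d$. The same construction
shows that none of them can be improved by a power.

\begin{thm}\label{thmstri}
Every compact manifold of dimension $d\geq2$ carries a smooth metric for which \eqref{stri} fails
for all the pairs $(p,q)$ above and all $s<\frac1p$. If $d=2$, the metric of Theorem
\ref{thminstab} can be chosen with this property.
\end{thm}

Let us compare this with earlier work. On the flat square torus, \eqref{nls} is uniformly well
posed for all $\sigma>0$ (J.~Bourgain \cite{Bo}); by Theorem \ref{thminstab}, an arbitrarily small
smooth perturbation of the metric moves the threshold from $0$ to $\frac12$. On $\mathbb S^2$ the
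threshold is $\frac14$ \cite{BGT1,BGT3}. Thomann \cite{Th} obtained instability for
$0<\sigma<\frac14$ on each surface with a stable periodic geodesic satisfying a Diophantine
condition. The paper \cite{ACMT} develops this construction of nonlinear quasimodes, and
\cite{QSZZ} treats other powers on $\mathbb S^2$. On tori of revolution, W.-M.~Wang \cite{WW} found
a non Lipschitz behaviour for $\sigma<\frac12$, but at times of order $k^{1/2}$ for data of
frequency $k\to\infty$. For bounded times her range is again $\sigma<\frac14$. To our knowledge, no
smooth compact surface was known on which uniform well-posedness fails for some $\sigma>\frac14$.

As for \eqref{stri}, the loss was known to be optimal at the endpoint $p=2$, on spheres of
dimension $d\geq3$ \cite{BGT2}. The question whether it can be reduced on general manifolds is
recorded in \cite{BSS}. Improvements under geometric assumptions can be found in \cite{HS1,HS2}.

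The exponent $\frac14$ comes from waves of frequency $h^{-1}$ which fill a tube of width $h^{1/2}$
around a closed geodesic. To go further one must also localize along the geodesic, and prevent the
packet from dispersing in that direction. We do this with a chain of narrow necks, each of which
carries a hyperbolic closed geodesic. The distances between the necks are tuned so that almost
$h^{-1/2}$ eigenvalues depend in an affine way on the angular momentum. A superposition of the
corresponding modes then rotates rigidly, and keeps a proportion $1/\log\frac1h$ of its mass in a
box of size almost $h^{1/2}\times h^{1/2}$.

Several ingredients are borrowed. The logarithmic concentration of eigenfunctions at the top of a
potential barrier, and the connection formulas there, are due to Y.~Colin de Verdi\`ere and
B.~Parisse \cite{CP}. An affine dispersion relation along a line of frequencies is also what
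produces the exponent $\frac12$ for the non elliptic Schr\"odinger equation on the torus
\cite{YW}. Our tuning is an analogue of dispersion compensation by coupled resonators in optics.
The last step, a decoherence of nonlinear phases justified by an energy estimate on logarithmic
times, follows \cite{BGT1,CCT,Th}.

We now describe the model on which we work.

\begin{assumption}\label{assump}
We fix $0<\eta<\frac18$, the integer $N=\lceil2/\eta\rceil$, a width $0<w\leq1$ and an integer
$m\geq2/w$. The small parameter $h$ satisfies $h^{-1}\in\N$. On $\R_x\times(\R/2\pi\Z)_\theta$ we
consider metrics
\begin{equation}\label{metric}
g_h=\rho(x)\,(w^2dx^2+d\theta^2),\qquad \rho=1+(wm)^{-2}Q_h,
\end{equation}
where $Q_h\in C_0^\infty(]0,30N[)$, $|Q_h|\leq1$, and each derivative of $Q_h$ is bounded by an
absolute constant.
\end{assumption}

\noindent The length $2\pi$ is only a normalization. For a circle of length $\ell$, one takes
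$m\in\frac{2\pi}{\ell}\N$ and adjusts the constant $B$ in \eqref{defB}. We put $L=\log\frac1h$ and
$$\mathcal A_\kappa(\tau,Y)=(2\pi)^{-1/4}\kappa\,\e^{-Y^2/4}
\exp\big(-i\eps\kappa^2\tau\,\e^{-Y^2/2}\big).$$
Theorem \ref{thminstab} will follow from the existence of approximate solutions of any order.

\begin{thm}\label{thmWKB}
For $h$ small enough there is a metric $g_h$ as in Assumption \ref{assump} with the following
property. For each $\tau_0\geq1$ there is $K\in\N$ such that, for each $P\in\N$, all sufficiently
small $h$, and all
$$h^{\frac12-3\eta}\leq\delta\leq h^{\eta},$$
there are a number $\Lambda\geq h^{-\eta}$ and smooth functions $v_\kappa$, $0\leq\kappa\leq1$,
defined for $0\leq t\leq T=\tau_0/\Lambda$ and supported in $0<x<30N$, with $v_0=0$ and
\begin{gather}
\|i\partial_tv_\kappa+\Delta v_\kappa-\eps|v_\kappa|^2v_\kappa\|_{L^2}\leq h^P,\label{W1}\\
\int_0^T\|v_\kappa\|_{L^\infty}^2dt\leq KL,\qquad
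\|(\Delta+m^2h^{-2})v_\kappa\|_{L^2}\leq h^{-3/2}\delta,\label{W2}\\
\|(v_\kappa-v_{\kappa'})(t)\|_{L^2}
=\delta\Big(\|(\mathcal A_\kappa-\mathcal A_{\kappa'})(\Lambda t,\cdot)\|_{L^2(\R)}+o(1)\Big).
\label{W3}
\end{gather}
Here $o(1)\to0$ as $h\to0$, uniformly in $\delta,\kappa,\kappa',t$.
\end{thm}

\begin{rem}
Unlike \cite{Th}, we construct the metric instead of treating a given one. Some restriction is
unavoidable above $\frac14$, as the sphere shows. Since $g_0$ is arbitrary outside $\mathcal U$, it
may have a geodesic satisfying the assumptions of \cite{Th}. Hence $\frac14$ is not the threshold
for all surfaces of that class. We do not decide the case $\sigma=\frac12$, and our metrics are not
analytic.
\end{rem}

In Section \ref{secWKB} we separate variables, choose the profile $Q_h$, and solve a cascade of
equations which gives Theorem \ref{thmWKB}. In Section \ref{secinstab} we place infinitely many
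such profiles side by side and prove Theorems \ref{thminstab} and \ref{thmstri}.

\begin{notations}
We write $a\lesssim b$ for $a\leq Cb$, and $a\sim b$ if also $b\lesssim a$. In Section
\ref{secWKB}, constants may depend on $\eta,w,m,\tau_0$ and on the order of the expansions. They
never depend on $h,j,\delta,\kappa$, and $o(1)$ is uniform in $j,\delta,\kappa$. We denote by
$\Rot(\phi)$ the rotation of $\R^2$ of angle $\phi$, by $(\mathbf e_1,\mathbf e_2)$ the canonical
basis, and $\langle y\rangle=(1+y^2)^{1/2}$.
\end{notations}

\section{The construction of approximate solutions}\label{secWKB}

Fix two smooth functions on $[-1,1]$, bounded by $1$ in modulus, positive on $]0,1]$ and equal to
$1$ on $[\frac34,1]$:
\begin{itemize}
\item the \emph{neck} $Q_{\rm n}$, which is even and equals $x^2$ for $|x|\leq\frac12$;
\item the \emph{ramp} $Q_{\rm r}$, which equals $x$ for $|x|\leq\frac12$ and vanishes for
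$x\leq-\frac34$.
\end{itemize}
The profile $Q_h$ is obtained by juxtaposing, from $x=0$ on, a ramp, $2N$ necks and a reflected
ramp. Consecutive pieces are separated by plateaus on which $Q_h=1$. Their lengths
$\ell_0,\dots,\ell_{2N}\in[4,7]$ will be chosen later. Whatever the choice, $Q_h$ is as in
Assumption \ref{assump}. On each ramp or neck we use its own coordinate $x\in[-1,1]$.

Let $I$ be the interval which joins the points $x=-\frac12$ of the two ramps. Norms on $I$ refer to
the measure $w\rho\,dx$. For $j\in\Z$ set
\begin{equation}\label{affine}
k_j=m(h^{-1}+j),\qquad \E_j=m^2(h^{-2}+2jh^{-1})=k_j^2-m^2j^2 .
\end{equation}
Both quantities are affine in $j$. We have
$-\Delta(\e^{ik_j\theta}v(x))=\e^{ik_j\theta}H_jv$, where
$$H_j=\rho^{-1}(-w^{-2}\partial_x^2+k_j^2),$$
and we regard $H_j$ as a self-adjoint operator on $L^2(I)$ with Dirichlet conditions. The equation
$H_jv=Ev$ reads
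\begin{equation}\label{ode}
v''+(\lambda^2Q_h-\lambda\nu)v=0,\qquad \lambda=\frac{\sqrt E}{m},\quad
\nu=\frac{w^2(k_j^2-E)}{\lambda}.
\end{equation}
The core of the paper is the next statement, in which
$$J=h^{-\frac12+2\eta}.$$

\begin{prop}\label{proplin}
For $h$ small, the lengths $\ell_i$ can be chosen so that each $H_j$, $|j|\leq J$, has a simple
eigenvalue $E_j$ with a real normalized eigenfunction $\psi_j$ satisfying the following.
\begin{enumerate}
\item[(a)] $|E_j-\E_j|\lesssim h$, and the rest of the spectrum of $H_j$ lies at distance
$\gtrsim(hL)^{-1}$ from $\E_j$.
\item[(b)] With $\gamma=\|\psi_0\|_{L^4}^4$, we have
$$\gamma\sim h^{-1/2}L^{-2},\qquad \|\psi_j-\psi_0\|_{L^4}=o(\gamma^{1/4}),\qquad
\|\psi_j\|_{L^\infty}\lesssim h^{-1/4}L^{-1/2}.$$
\item[(c)] On an interval $I_h$ of length $\sim h^{1/2}$, contained in the first neck and
independent of $j$, we have $\psi_j\gtrsim h^{-1/4}L^{-1/2}$.
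\end{enumerate}
\end{prop}

\subsection{Preliminaries: the linear equation on a neck and on a ramp}

Let $\lambda$ be large and $|\nu|\leq1$. On a plateau, set $\omega=\sqrt{\lambda^2-\lambda\nu}$ and
attach to a real solution $v$ of \eqref{ode} the vector $V=(v,-v'/\omega)$, which we identify with
$v-iv'/\omega\in\mathbb C$. Crossing a plateau of length $\ell$ multiplies $V$ by
$\Rot(\omega\ell)$.

Let $f_{\rm e},f_{\rm o}$ solve $f''+(y^2-\nu)f=0$, with Cauchy data $(1,0)$ and $(0,1)$ at $y=0$.
On a neck, let $v_{\rm e},v_{\rm o}$ be the solutions of \eqref{ode} which equal
$\lambda^{1/4}f_{\rm e}(\sqrt\lambda x)$ and $\lambda^{1/4}f_{\rm o}(\sqrt\lambda x)$ for
$|x|\leq\frac12$. On the part $[-\frac12,1]$ of the ramp, let $v_{\rm r}$ be the solution which is
given for $|x|\leq\frac12$ by
$$\lambda^{1/6}\Big(\Ai(z(x))-\frac{\Ai(z(-\frac12))}{\Bi(z(-\frac12))}\Bi(z(x))\Big),\qquad
z(x)=-\lambda^{2/3}\Big(x-\frac\nu\lambda\Big).$$
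It vanishes at $x=-\frac12$, and the term containing $\Bi$ is exponentially small, together with
its derivative. For $\bullet\in\{{\rm e,o,r}\}$ we write
$V_\bullet(1)=A_\bullet\e^{i\phi_\bullet}$ with $A_\bullet>0$.

\begin{lem}\label{lemscat}
There are smooth functions $A^0_\bullet>0$ and $\Psi_\bullet$ such that, uniformly in
$|\nu|\leq1$,
\begin{equation}\label{phase}
A_\bullet=A^0_\bullet(\nu)+O(\lambda^{-1}),\qquad
\phi_\bullet=\lambda S_\bullet-\beta_\bullet\nu\log\lambda+\Psi_\bullet(\lambda^{-1},\nu)
+O(\lambda^{-2}).
\end{equation}
Here $S_{\rm e}=S_{\rm o}=\int_0^1\sqrt{Q_{\rm n}}$, $S_{\rm r}=\int_0^1\sqrt{Q_{\rm r}}$,
$\beta_{\rm e}=\beta_{\rm o}=\frac14$, $\beta_{\rm r}=0$, and
$\Psi_{\rm e}(0,0)-\Psi_{\rm o}(0,0)=\frac\pi4$. Moreover
\begin{equation}\label{pointwise}
|v_{\rm e}|+|v_{\rm o}|\lesssim(|x|+\lambda^{-1/2})^{-1/2},\qquad
|v_{\rm r}|\lesssim(|x|+\lambda^{-2/3})^{-1/4}.
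\end{equation}
\end{lem}

\begin{proof}
We have $f_{\rm e}=\e^{iy^2/2}{}_1F_1(a;b;-iy^2)$ with $(a,b)=(\frac{1+i\nu}4,\frac12)$, and
$f_{\rm o}=y\,\e^{iy^2/2}{}_1F_1(a;b;-iy^2)$ with $(a,b)=(\frac{3+i\nu}4,\frac32)$. The classical
expansions \cite[\S13.7, \S9.7]{DLMF} give, as $y,z\to+\infty$,
\begin{align}
f_\bullet(y)&\simeq\Re\Big[\mu_\bullet(\nu)\,y^{-\frac{1+i\nu}2}\e^{iy^2/2}
\Big(1+\sum_{n\geq1}\pi_n(\nu)y^{-2n}\Big)\Big],\qquad
\mu_\bullet=\frac{2\Gamma(b)\e^{-i\pi a/2}}{\Gamma(\bar a)},\label{weber}\\
\Ai(-z)&\simeq\Re\Big[\pi^{-1/2}z^{-1/4}\e^{i(\frac23z^{3/2}-\frac\pi4)}
\Big(1+\sum_{n\geq1}\pi'_nz^{-3n/2}\Big)\Big].\nonumber
\end{align}
The $\pi_n$ are polynomials and the $\pi_n'$ are constants. These expansions are uniform in
$|\nu|\leq1$ and may be differentiated, and the brackets are formal solutions of the respective
equations. They imply \eqref{pointwise} for $|x|\leq\frac12$. Note that
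$\arg\mu_{\rm e}(0)=-\frac\pi8$ and $\arg\mu_{\rm o}(0)=-\frac{3\pi}8$.

Let $Q$ be $Q_{\rm n}$ or $Q_{\rm r}$, and $\Phi(x)=\int_0^x\sqrt Q$. On $[\frac14,\frac12]$ the
expansions show that $(v_\bullet,\lambda^{-1}v_\bullet')$ equals
$\Re(\tilde v,\lambda^{-1}\tilde v')+O(\lambda^{-3})$, where
$$\tilde v=\lambda^{-i\beta_\bullet\nu}\e^{i\lambda\Phi}(a_0+\lambda^{-1}a_1+\lambda^{-2}a_2).$$
The $a_n(x,\nu)$ are smooth, $a_0$ does not vanish, and
$$2i\Phi'a_n'+(i\Phi''-\nu)a_n=-a_{n-1}'',\qquad a_{-1}=0 .$$
Extend the $a_n$ to $[\frac14,1]$ by solving these equations. Then $\tilde v$ solves \eqref{ode} up
to $O(\lambda^{-2})$. Gronwall's inequality, applied to $|u|^2+|u'|^2/(\lambda^2Q-\lambda\nu)$ with
$u=v_\bullet-\Re\tilde v$, shows that the approximation persists on $[\frac14,1]$. This completes
the proof of \eqref{pointwise}.

On $[\frac34,1]$ write
$\tilde v'-i\omega\tilde v=\lambda^{-i\beta_\bullet\nu}\e^{i\lambda\Phi}\,\mathfrak b$. The
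function $\mathfrak b$ is bounded with all its $x$-derivatives, and
$\mathfrak b'+i(\lambda+\omega)\mathfrak b=O(\lambda^{-2})$, again with all $x$-derivatives. By
iteration $\mathfrak b=O(\lambda^{-3})$. Hence $V_\bullet(1)=\tilde v(1)+O(\lambda^{-3})$, which
gives \eqref{phase}. Finally, the amplitudes $a_0$ of $v_{\rm e}$ and $v_{\rm o}$ solve the same
first order equation, so their ratio is everywhere $\mu_{\rm e}/\mu_{\rm o}$.
\end{proof}

Set $\Theta=\frac12(\phi_{\rm e}+\phi_{\rm o})$ and $\alpha=\frac12(\phi_{\rm e}-\phi_{\rm o})$.
From now on $|\nu|\leq\nu_0$, with $\nu_0$ so small that $|\alpha-\frac\pi8|\leq\frac\pi{16}$ for
large $\lambda$. By parity,
\begin{equation}\label{parity}
\begin{aligned}
V_{\rm e}(1)&=A_{\rm e}\Rot(\Theta)(\cos\alpha,\sin\alpha),&
V_{\rm e}(-1)&=A_{\rm e}\Rot(-\Theta)(\cos\alpha,-\sin\alpha),\\
V_{\rm o}(1)&=A_{\rm o}\Rot(\Theta)(\cos\alpha,-\sin\alpha),&
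V_{\rm o}(-1)&=-A_{\rm o}\Rot(-\Theta)(\cos\alpha,\sin\alpha).
\end{aligned}
\end{equation}
Therefore crossing a neck multiplies $V$ by
\begin{equation}\label{transfer}
\Rot(\Theta)D\Rot(\Theta),\qquad
D=\begin{pmatrix}0&-\cot\alpha\\ \tan\alpha&0\end{pmatrix}.
\end{equation}
The identity $D^2=-\mathrm{Id}$ will be essential. It says that two necks at a resonant distance
are transparent.

\subsection{The choice of the lengths and proof of Proposition \ref{proplin}}

Let $v_-$ be the solution of \eqref{ode} on $I$ which equals $v_{\rm r}$ on the left ramp, and let
$v_+$ be the one which equals the reflection of $v_{\rm r}$ on the right ramp. Let $x_*$ be the
right end of the last plateau. Define
$$\phi_i=\omega\ell_i+2\Theta\quad(0<i<2N),\qquad
\phi_i=\omega\ell_i+\Theta+\phi_{\rm r}\quad(i=0,2N).$$
Since $V_+(x_*)=A_{\rm r}\Rot(-\phi_{\rm r})\mathbf e_1$, formula \eqref{transfer} gives
$\det(V_+,V_-)(x_*)=A_{\rm r}^2G$, where
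\begin{equation}\label{defG}
G=\big\langle\Rot(\phi_{2N})D\,\Rot(\phi_{2N-1})D\cdots D\,\Rot(\phi_0)\mathbf e_1,
\mathbf e_2\big\rangle .
\end{equation}
Thus $E$ is an eigenvalue of $H_j$ exactly when $G=0$.

We first study a limiting form of $G$. For $\zeta\in\R$ and $s\in\R^N$ set
$$\phi_0^*=\frac\pi8+\zeta,\quad \phi^*_{2n-1}=s_n\ \ (1\leq n\leq N),\quad
\phi^*_{2n}=\zeta\ \ (1\leq n<N),\quad \phi^*_{2N}=-\frac\pi8-N\zeta .$$
Let $G_*(\zeta,s)$ be given by \eqref{defG} with these phases and with $\alpha=\frac\pi8$.

\begin{lem}\label{lemjet}
The map $\mathcal J_*:s\mapsto(\partial_\zeta^rG_*(0,s))_{0\leq r<N}$ vanishes at $s=0$, and its
differential there is invertible.
\end{lem}

\begin{proof}
For $s=0$ each block $D\Rot(s_n)D$ equals $-\mathrm{Id}$, and the phases of even index add up to
$0$. So $G_*(\zeta,0)=0$ for all $\zeta$. The phases which precede the $n$th block add up to
$\theta_n=\frac\pi8+n\zeta$, whence
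$$\partial_{s_n}G_*(\zeta,0)=(-1)^{N-1}\big\langle D\Rot(\tfrac\pi2)D\,\Rot(\theta_n)\mathbf e_1,
\Rot(\theta_n)\mathbf e_2\big\rangle
=(-1)^N\big(\tan^2\!\tfrac\pi8\cos^2\theta_n+\cot^2\!\tfrac\pi8\sin^2\theta_n\big).$$
As $\tan^2\frac\pi8=3-2\sqrt2$ and $\cot^2\frac\pi8=3+2\sqrt2$, this equals
$$(-1)^N(3-2\cos2n\zeta+2\sin2n\zeta).$$
Its $r$th derivative at $\zeta=0$ is $n^r$ times a nonzero number depending only on $r$ and $N$.
The Vandermonde matrix $(n^r)$ is invertible.
\end{proof}

\begin{lem}\label{lemtune}
For $h$ small, the $\ell_i\in[4,7]$ can be chosen so that, for $|j|\leq J$ and $E=\E_j$,
$$G=O(h^2),\qquad \nu=o(1),\qquad \alpha=\frac\pi8+o(1),\qquad
\phi_i=\phi_i^*(0,0)+o(1)\mod2\pi .$$
\end{lem}

\begin{proof}
Let $J_0=h^{-\frac12+\eta}$, and treat $j=J_0\zeta$, $|\zeta|\leq1$, as a real variable. For
$E=\E_j$ we have
$$\lambda=h^{-1}\sqrt{1+2hJ_0\zeta},\qquad \nu=w^2m^2J_0^2\zeta^2/\lambda .$$
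Since $hJ_0^2=h^{2\eta}$, the functions $\lambda-h^{-1}-j$, $\nu$, $\omega-\lambda$ and
$\lambda^{-1}$ are $O(h^{2\eta})$ in $C^N([-1,1])$, while $\log\lambda$ is $O(L)$ in that space.

Denote by $\tilde\phi_i,\tilde\alpha$ the quantities $\phi_i,\alpha$ computed from \eqref{phase}
without the remainders $O(\lambda^{-2})$. In $C^N([-1,1])$, uniformly in $\ell_i\in[4,7]$,
\begin{equation}\label{tildephi}
\tilde\phi_i=(h^{-1}+j)(\ell_i+S_i)+\Psi_i+O(h^{2\eta}L),\qquad
\tilde\alpha=\frac\pi8+O(h^{2\eta}),
\end{equation}
with constants $S_i\in\,]0,2]$ and $\Psi_i\in\R$. Let $b_i=\partial_\zeta\phi_i^*$, which is a
constant, and choose $\vartheta_i\in[0,2\pi[$ such that
$b_i/(hJ_0)+\vartheta_i+\Psi_i\in2\pi\Z$. For $|s|\leq1$ we take
\begin{equation}\label{lengths}
\ell_i=2\pi-S_i+\frac{b_i}{J_0}+h\big(\phi_i^*(0,s)+\vartheta_i\big),
\end{equation}
which belongs to $[4,7]$ for small $h$. Because $h^{-1}\in\N$ and $hJ_0\to0$, \eqref{tildephi}
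becomes
\begin{equation}\label{alias}
\tilde\phi_i-2\pi j=\phi_i^*(\zeta,s)+o(1)\quad\text{in }C^N([-1,1]),
\end{equation}
up to a constant in $2\pi\Z$.

Let $G_h(\zeta,s)$ be given by \eqref{defG} with the phases $\tilde\phi_i-2\pi j$ and the angle
$\tilde\alpha$. When $j$ is an \emph{integer}, the term $2\pi j$ has no effect on \eqref{defG}, so
\begin{equation}\label{GGh}
G=G_h(j/J_0,s)+O(h^2).
\end{equation}
By \eqref{alias}, $G_h\to G_*$ in $C^N([-1,1])$, uniformly in $s$. In particular the continuous
maps $\mathcal J_h(s)=(\partial_\zeta^rG_h(0,s))_{0\leq r<N}$ converge uniformly to
$\mathcal J_*$. By Lemma \ref{lemjet}, any sufficiently small closed ball centred at $0$ is sent
into itself by $s\mapsto s-d\mathcal J_*(0)^{-1}\mathcal J_h(s)$, once $h$ is small. Brouwer's
theorem provides $s(h)\to0$ with $\mathcal J_h(s(h))=0$.

We use $s=s(h)$ in \eqref{lengths}. Taylor's formula gives $|G_h(\zeta,s(h))|\lesssim|\zeta|^N$.
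For $|j|\leq J$ we have $|\zeta|\leq h^\eta$, and $N\eta\geq2$. The lemma now follows from
\eqref{GGh} and \eqref{alias}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proplin}]
Let $|j|\leq J$ and $|E-\E_j|\leq c/h$, with $c$ so small that $|\nu|\leq\nu_0$. The matrices
\eqref{transfer} and their inverses are bounded, so $|V_-|\sim1$ on every plateau. By
\eqref{parity}, on the $i$th neck
\begin{equation}\label{coeff}
v_-=X_iv_{\rm e}+X_i'v_{\rm o},\qquad |X_i|+|X_i'|\sim1 .
\end{equation}
Then \eqref{pointwise} yields $1\lesssim\int_{I\cap\{x<x_*\}}v_-^2\lesssim L$ and
$\int_{I\cap\{x>x_*\}}v_+^2\lesssim1$.

Write $(v_\pm-ihv_\pm')(x_*)=\varrho_\pm\e^{i\vartheta_\pm}$, with $\vartheta_\pm$ continuous in
$E$. Since $h\omega\sim1$, we have $\varrho_\pm\sim1$. Integrating the identity
$\partial_x(v'\partial_Ev-v\,\partial_Ev')=w^2\rho v^2$ from the ends of $I$, where $v_-$ or $v_+$
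vanishes for all $E$, we get
$$\partial_E(\vartheta_--\vartheta_+)=hw^2\Big(\varrho_-^{-2}\int_{I\cap\{x<x_*\}}\rho v_-^2\,dx
+\varrho_+^{-2}\int_{I\cap\{x>x_*\}}\rho v_+^2\,dx\Big).$$
Hence $h\lesssim\partial_E(\vartheta_--\vartheta_+)\lesssim hL$. The eigenvalues, which are simple,
are the $E$ such that $\vartheta_--\vartheta_+\in\pi\Z$. At $E=\E_j$ we have
$|\sin(\vartheta_--\vartheta_+)|\sim|G|\lesssim h^2$. This proves (a).

Let $y_j$ be the solution $v_-$ at $E=E_j$. On the right ramp it is a bounded multiple of $v_+$.
Passing from $\E_j$ to $E_j$ changes $\lambda$ and $\nu$ by $O(h^2)$, so the three limits in Lemma
\ref{lemtune} remain true. At the entrance of the $i$th neck,
$$V_-=A_{\rm r}\Rot(-\Theta)\,\Rot(\phi_{i-1})D\cdots D\,\Rot(\phi_0)\mathbf e_1 .$$
When we compare this with \eqref{parity}, the factor $\Rot(-\Theta)$ cancels. Thus $(X_i,X_i')$ has
a nonzero limit as $h\to0$, uniformly in $j$ and independent of $j$. In the coordinate of the
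$i$th neck, we deduce that
\begin{equation}\label{conv}
h^{1/4}y_j(\sqrt h\,y)\longrightarrow F_i(y)
\end{equation}
locally uniformly, where $F_i$ is a nonzero solution of $F''+y^2F=0$. The left side is
$O(\langle y\rangle^{-1/2})$ on the whole neck. The ramps and plateaus contribute $O(L)$ to
$\|y_j\|_{L^4}^4$. By dominated convergence,
$$\|y_0\|_{L^4}^4\sim h^{-1/2},\qquad \|y_j-y_0\|_{L^4}^4=o(h^{-1/2}),$$
and \eqref{pointwise} gives $\|y_j\|_{L^\infty}\lesssim h^{-1/4}$.

Finally, by \eqref{weber} and an integration by parts,
$$\int_0^Y(Xf_{\rm e}+X'f_{\rm o})^2(\pm y)\,dy
=\tfrac12|X\mu_{\rm e}\pm X'\mu_{\rm o}|^2\log Y+O(1)$$
for $Y\geq1$ and bounded $X,X'$. We use this with $Y=\frac12\sqrt\lambda$. Since $\rho=1+O(x^2)$
on the necks, and $\mu_{\rm e}(0),\mu_{\rm o}(0)$ are independent over $\R$, we obtain
$\|y_j\|_{L^2}^2=(c_*+o(1))L$ with $c_*>0$ independent of $j$. So $\psi_j=y_j/\|y_j\|_{L^2}$
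satisfies (b). Property (c) follows from \eqref{conv}, after changing the sign of all the $\psi_j$
if necessary.
\end{proof}

We record two consequences. Let $\Pi_j$ be the orthogonal projector on $\psi_j^\perp$. If
$r\perp\psi_j$ lies in the domain of $H_j$ and $(H_j-\E_j)r=f$, then (a) gives
$\|r\|_{L^2}\lesssim hL\|f\|_{L^2}$. Taking the scalar product with $r$ gives
$\|r'\|_{L^2}\lesssim L\|f\|_{L^2}$. Therefore
\begin{equation}\label{resolvent}
\|r\|_{L^\infty}\lesssim h^{1/2}L\|f\|_{L^2}.
\end{equation}
The second consequence concerns the ends of $I$. Call a family of functions \emph{negligible at
the ends} if it is $O(h^\infty)$ in $L^2([-\frac12,x'])$ on both ramps, for every $x'<0$.

\begin{lem}\label{lemends}
Let $E\in\{E_j,\E_j\}$, and let $f$ be in the domain of $H_j$ with $\|f\|_{L^2}\lesssim h^{-C}$. If
$(H_j-E)f$ is negligible at the ends, then so are $f$ and $f'$.
\end{lem}

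\begin{proof}
On $[-\frac12,x']$ we have $k_j^2-E\rho=w^{-2}(\lambda\nu-\lambda^2x)\gtrsim h^{-2}$. For a smooth
real cutoff $\xi$ vanishing for $x\geq x'$, an integration by parts gives
$$\|(\xi f)'\|_{L^2}+h^{-1}\|\xi f\|_{L^2}\lesssim\|\xi'f\|_{L^2}+h\|\xi(H_j-E)f\|_{L^2}.$$
Iterating with nested cutoffs gains a power of $h$ at each step.
\end{proof}

\noindent This applies in particular to $\psi_j$. We fix a cutoff $\chi(x)$, compactly supported in
the interior of $I$, equal to $1$ at distance $\geq\frac14$ from its ends, and with derivatives
bounded uniformly in $h$.

\subsection{The nonlinear analysis and proof of Theorem \ref{thmWKB}}

Set
\begin{equation}\label{defB}
B=(2\pi)^{-1/4}\delta^{1/2},\qquad \Lambda=B^2\gamma\sim\delta h^{-1/2}L^{-2}.
\end{equation}
The bounds on $\delta$ give $\Lambda\geq h^{-\eta}$ and $\delta J\geq h^{-\eta}$. We look for a
solution of the form
\begin{equation}\label{ansatz}
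B\sum_{|j|\leq J}\e^{i(k_j\theta-\E_jt)}W_j(\Lambda t,x).
\end{equation}
A dot denotes the derivative in $\tau=\Lambda t\in[0,\tau_0]$, and $W_j=0$ for $|j|>J$. Since $k_j$
and $\E_j$ are affine in $j$, the equation in \eqref{nls} becomes
\begin{equation}\label{eqW}
i\dot W_j=\Lambda^{-1}(H_j-\E_j)W_j+\eps\gamma^{-1}\Cu_j(W,W,W),\qquad j\in\Z,
\end{equation}
where $\Cu_j(U,U',U'')=\sum_{j_1-j_2+j_3=j}U_{j_1}\overline{U'_{j_2}}U''_{j_3}$.

We expand formally $W=\sum_n\delta^nW^n$, with $W_j^n=c_j^n\psi_j+r_j^n$, $r_j^n\perp\psi_j$ and
$r^0=0$. Put $\Cu_j^n=\sum_{n_1+n_2+n_3=n}\Cu_j(W^{n_1},W^{n_2},W^{n_3})$. For $|j|\leq J$ we
impose the cascade
\begin{align}
i\dot c_j^n&=\Lambda^{-1}(E_j-\E_j)c_j^n+\eps\gamma^{-1}\langle\Cu^n_j,\psi_j\rangle,\label{eqc}\\
(H_j-\E_j)r_j^{n+1}&=\delta^{-1}\Lambda\,\Pi_j\big(i\dot r_j^n-\eps\gamma^{-1}\Cu_j^n\big),
\label{eqr}
\end{align}
with $c_j^0(0)=\kappa\pi^{-1/2}\delta\,\e^{-\delta^2j^2}$ and $c^n(0)=0$ for $n\geq1$.

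For an integer $l\geq2$ let $\varpi_j=\delta\langle\delta j\rangle^{-l}$ and
$\|c\|_l=\sup_j|c_j|/\varpi_j$. For a family of functions, $\|r\|_l$ denotes the norm of the
sequence $(\|r_j\|_{L^\infty})_j$. As $\varpi*\varpi\lesssim\varpi$, we have
\begin{equation}\label{algebra}
\|c*c'\|_l\lesssim\|c\|_l\|c'\|_l,\qquad
\|c\|_{\ell^1}+\delta^{-1/2}\|c\|_{\ell^2}\lesssim\|c\|_l .
\end{equation}
If $U_j=c_j\psi_j+r_j$, we put $\|U\|_l=\|c\|_l+\|r\|_l$. By Proposition \ref{proplin}(b),
$$\|U_j\|_{L^4}\lesssim\gamma^{1/4}\varpi_j\|U\|_l,\qquad
\|U_j\|_{L^\infty}\lesssim h^{-1/4}L^{-1/2}\varpi_j\|U\|_l .$$
H\"older's inequality then shows that, for $U,U',U''$ of norm at most $1$,
\begin{equation}\label{tri}
\gamma^{-1}|\langle\Cu_j(U,U',U''),\psi_j\rangle|\lesssim\varpi_j\quad(|j|\leq J),\qquad
\gamma^{-1}\|\Cu_j(U,U',U'')\|_{L^2}\lesssim L^{1/2}\varpi_j\quad(j\in\Z).
\end{equation}

By Poisson's formula,
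$$A(y):=\sum_{j\in\Z}\pi^{-1/2}\delta\,\e^{-\delta^2j^2}\e^{ijy}
=\sum_{n\in\Z}\e^{-(y-2\pi n)^2/(4\delta^2)}.$$
Let $\tilde c_j(\tau)$ be the Fourier coefficients of
$A_\kappa=\kappa A\exp(-i\eps\kappa^2\tau A^2)$. This function solves
$i\dot A_\kappa=\eps|A_\kappa|^2A_\kappa$. Expanding the exponential and using \eqref{algebra}, we
see that $\|\tilde c\|_l\lesssim1$ on $[0,\tau_0]$ for every $l$.

\begin{lem}\label{lemcascade}
For $h$ small, \eqref{eqc}--\eqref{eqr} has a smooth solution on $[0,\tau_0]$. For all $l,n,k$,
$$\|c^0-\tilde c\|_l=o(1),\qquad \|\partial_\tau^kW^n\|_l\lesssim1,\qquad
\|(H_j-\E_j)r_j^n\|_{L^2}\lesssim h^{-1/2}\varpi_j .$$
Moreover $\partial_\tau^kW_j^n$ and its $x$-derivative are negligible at the ends.
\end{lem}

\begin{proof}
For $n=0$, \eqref{eqc} is a closed system of ordinary differential equations. By Proposition
\ref{proplin},
$$\Lambda^{-1}(E_j-\E_j)=o(1),\qquad
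\gamma^{-1}\langle\psi_{j_1}\psi_{j_2}\psi_{j_3},\psi_j\rangle=1+o(1).$$
Truncating $\tilde c$ to $|j|\leq J$ changes it by at most
$(\delta J)^{-1}\|\tilde c\|_{l+1}=O(h^\eta)$ in the norm $\|\cdot\|_l$. So the truncation has the
right initial value, and it solves the system up to $o(1)$ in that norm. By \eqref{algebra},
Gronwall's inequality and a continuity argument, $c^0$ exists on $[0,\tau_0]$ and
$\|c^0-\tilde c\|_l=o(1)$. Differentiating the system bounds the derivatives of $c^0$.

Suppose that $W^0,\dots,W^n$ have been constructed. As $\delta^{-1}\Lambda\sim h^{-1/2}L^{-2}$,
\eqref{tri} shows that the right side of \eqref{eqr} and its $\tau$-derivatives are
$O(h^{-1/2}L^{-3/2}\varpi_j)$ in $L^2$. Then \eqref{resolvent} gives
$\|\partial_\tau^kr^{n+1}\|_l\lesssim1$. Equation \eqref{eqc} at rank $n+1$ is now an inhomogeneous
$\R$-linear system for $c^{n+1}$. By \eqref{tri}, its operator, its source and their
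$\tau$-derivatives are bounded for the norm $\|\cdot\|_l$. Gronwall's inequality gives the bounds
on $c^{n+1}$.

Finally, $\Pi_j$ only subtracts a polynomially bounded multiple of $\psi_j$. So the right side of
\eqref{eqr} and its $\tau$-derivatives are negligible at the ends by induction, and Lemma
\ref{lemends} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmWKB}]
Let $W=\sum_{n\leq n_0}\delta^nW^n$, and let $v_\kappa$ be the product of \eqref{ansatz} by
$\chi$. Then $v_0=0$. By Lemma \ref{lemcascade}, the cutoff changes all the $L^2$ norms below by
$O(h^\infty)$.

For $|j|\leq J$, the cascade cancels all the terms of \eqref{eqW}, except
$i\delta^{n_0}\dot r_j^{n_0}$ and cubic terms which carry a factor $\delta^{n_0}$ at least. By
\eqref{tri} the error is $O(L^{1/2}\delta^{n_0}\varpi_j)$ in $L^2$. For $|j|>J$ only the cubic term
is present, and it is $O(L^{1/2}\varpi_j)$. Since $\delta\leq h^\eta$ and
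$\delta J\geq h^{-\eta}$, the left side of \eqref{W1} is
$$O\big(B\Lambda L^{1/2}(h^{\eta n_0}+h^{\eta(l-1)})\big).$$
As $B\Lambda\lesssim h^{-1/2}$, we get \eqref{W1} by taking $n_0$ and $l$ large.

Next,
$$\|v_\kappa\|_{L^\infty}\leq CBh^{-1/4}L^{-1/2}\big(\|\tilde c\|_{\ell^1}+o(1)\big),$$
where $C$ and $\tilde c$ do not depend on $n_0$. Thus $\|v_\kappa\|^2_{L^\infty}\leq C'\Lambda L$
for small $h$, with $C'$ independent of $P$. This is the first bound in \eqref{W2}. For the second
one, we use $\E_j-m^2h^{-2}=2m^2j/h$ and Lemma \ref{lemcascade} to get
$$\|(\Delta+m^2h^{-2})v_\kappa\|_{L^2}\lesssim B\delta^{1/2}\big(h^{-1}\delta^{-1}+h^{-1/2}\big)
\lesssim h^{-1}\leq h^{3\eta}h^{-3/2}\delta .$$

Lastly, by \eqref{algebra} and Lemma \ref{lemcascade}, replacing $W_j$ with $\tilde c_j\psi_j$
changes $v_\kappa$ by $o(B\delta^{1/2})=o(\delta)$ in $L^2$. Parseval's formula gives
$$\|(v_\kappa-v_{\kappa'})(t)\|_{L^2}
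=B\|(A_\kappa-A_{\kappa'})(\Lambda t,\cdot)\|_{L^2(-\pi,\pi)}+o(\delta),$$
and the change of variable $y=\delta Y$ yields \eqref{W3}.
\end{proof}

\section{The instability}\label{secinstab}

\subsection{The error estimate}

The next statement is a variant of \cite[Proposition 3.1]{Th}. The constant $K$ may be large, and
this is why we need approximations of arbitrary order.

\begin{prop}\label{properr}
For each compact surface $(M,g)$ there are $C_g,h_g>0$ with the following property. Let
$h\leq h_g$, $K\geq1$, $T\leq1$, and let $v$ be smooth on $[0,T]\times M$ with
$$\int_0^T\|v\|^2_{L^\infty}dt\leq KL,\qquad \|v\|_{H^2}\leq h^{-3},\qquad
\|i\partial_tv+\Delta v-\eps|v|^2v\|_{L^2}\leq h^{C_gK}.$$
Then the solution $u$ of \eqref{nls} with $u(0)=v(0)$ is smooth on $[0,T]$, and
$\|u-v\|_{H^1}\leq h$ there.
\end{prop}

\begin{proof}
Constants depend only on $(M,g)$. The problem is locally well posed in the algebra $H^2$, and a
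smooth solution persists while it is bounded in $L^\infty$. As long as
$\|u-v\|_{L^\infty}\leq1$, we have $\int\|u\|^2_{L^\infty}dt\leq4KL$. Using
$\||u|^2u\|_{H^2}\leq C\|u\|_{L^\infty}^2\|u\|_{H^2}$, Duhamel's formula and Gronwall's inequality,
we find
$$\|u\|_{H^2}\leq h^{-3-CK},\qquad \|u-v\|_{L^2}\leq h^{(C_g-C)K}.$$
In dimension $2$ it follows that
$$\|u-v\|_{L^\infty}+\|u-v\|_{H^1}\leq C\|u-v\|_{L^2}^{1/2}\|u-v\|_{H^2}^{1/2}
\leq Ch^{((C_g-2C)K-3)/2}.$$
For $C_g$ large and $h_g$ small the right side is at most $h$, which closes the continuity
argument.
\end{proof}

\subsection{The instability argument}\label{secglue}

We first build the metric. Write $\mathcal U=\,]0,r_0[\times\R/2\pi\Z$ and $g_0=dr^2+d\theta^2$.
For $n\geq1$ let $\eta_n=1/(n+8)$, and let $N_n$ be the corresponding integer. We make three
successive choices.
\begin{enumerate}
\item Take $r_n$ and $w_n$ so that the intervals $[r_n,r_n+30N_nw_n]$ are disjoint and lie in a
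compact subset of $]0,r_0[$. On the $n$th one we use the coordinate $x=(r-r_n)/w_n$.
\item Take $m_n$ so large that the function $r\mapsto(w_nm_n)^{-2}Q_h((r-r_n)/w_n)$ has
$C^{n+n_1}$ norm at most $2^{-n-n_1}$. By Assumption \ref{assump} this can be done independently of
$h$. Here $n_1$ is a fixed integer, as large as we wish.
\item Apply Theorem \ref{thmWKB} with $\tau_0=n^2$, which gives $K_n$, and then with $P=nK_n$. Take
$h_n\leq(2m_n)^{-n}$ so small that the theorem holds, that the $o(1)$ in \eqref{W3} is at most
$1/n$ in modulus, and that $n^2h_n^{\eta_n}\leq1/n$. Any smaller admissible value of $h_n$ would do
as well.
\end{enumerate}
We define
\begin{equation}\label{final}
g=\rho(r)(dr^2+d\theta^2),\qquad
\rho(r)=1+\sum_{n\geq1}(w_nm_n)^{-2}Q_{h_n}\Big(\frac{r-r_n}{w_n}\Big)
\end{equation}
on $\mathcal U$, and $g=g_0$ elsewhere. The series converges in $C^\infty$. So $g$ is smooth, and
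it belongs to any prescribed neighbourhood of $g_0$ if $n_1$ is large. On the $n$th band it
coincides with $g_{h_n}$.

\begin{proof}[Proof of Theorem \ref{thminstab}]
Let $0<\sigma<\frac12$ and $R>0$. Put $\omega_n=m_n/h_n$ and $\delta_n=R\,\omega_n^{-\sigma}$. Then
$\log\delta_n/\log h_n\to\sigma$, so $\delta_n$ is in the range of Theorem \ref{thmWKB} for large
$n$. Let $\Lambda_n$ and $v_{\kappa,n}$ be given by that theorem. We extend $v_{\kappa,n}$ by $0$
to $M$, and set
$$\kappa_n=1-\frac1n,\qquad t_n=\frac{n^2}{\Lambda_n}\leq\frac1n .$$
By \eqref{W2} and \eqref{W3}, $\|v_{\kappa,n}\|_{H^2}\leq h_n^{-3}$ for large $n$. As soon as
$n\geq C_g$ also holds, Proposition \ref{properr} applies. It gives smooth solutions
$u_{1,n},u_{2,n}$ of \eqref{nls} with
$$\sup_{[0,t_n]}\|u_{1,n}-v_{1,n}\|_{H^\sigma}\leq h_n,\qquad
\sup_{[0,t_n]}\|u_{2,n}-v_{\kappa_n,n}\|_{H^\sigma}\leq h_n .$$
The spectral theorem and the inequality $|X^{\sigma/2}-1|\leq|X-1|$ for $X\geq0$ yield
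$$\big|\|f\|_{H^\sigma}-\omega_n^\sigma\|f\|_{L^2}\big|
\leq\omega_n^{\sigma-2}\|(1-\Delta-\omega_n^2)f\|_{L^2}.$$
With \eqref{W2} and \eqref{W3}, we obtain, uniformly in $\kappa,\kappa'$ and $t\in[0,t_n]$,
$$\|(v_{\kappa,n}-v_{\kappa',n})(t)\|_{H^\sigma}
=R\,\|(\mathcal A_\kappa-\mathcal A_{\kappa'})(\Lambda_nt,\cdot)\|_{L^2(\R)}+o(1).$$
Taking $t=0$, we see that the $H^\sigma$ norms of both initial data tend to $R$, and that their
difference tends to $0$. At $t=t_n$, since $n^2(1-\kappa_n^2)=2n-1$,
$$\|(\mathcal A_1-\mathcal A_{\kappa_n})(n^2,\cdot)\|_{L^2}^2
=1+\kappa_n^2-\frac{2\kappa_n}{\sqrt{2\pi}}\int_\R\e^{-Y^2/2}\cos\big((2n-1)\e^{-Y^2/2}\big)dY .$$
The integral tends to $0$ by the Riemann--Lebesgue lemma, applied in the variable $\e^{-Y^2/2}$ on
each half-line. Therefore
$$\|(u_{1,n}-u_{2,n})(t_n)\|_{H^\sigma}\longrightarrow\sqrt2\,R ,$$
and the choice $R=C/2$ gives the instability of Definition \ref{definstab}.
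\end{proof}

\subsection{The loss of derivatives for the linear equation}

\begin{proof}[Proof of Theorem \ref{thmstri}]
Let $z\in\R^{d-2}$, this variable being absent if $d=2$. Every $d$-manifold contains an open set
diffeomorphic to $]0,r_0[\times\mathbb S^1\times\{|z|<2\}$. With $\rho$ as in \eqref{final}, choose
a smooth metric which equals
$$\rho\,dr^2+\frac{\rho}{1+\rho|z|^2}\,d\theta^2+dz^2$$
near the closure of the union of the bands times $\{|z|\leq1\}$. If $d=2$ we take the metric of
Section \ref{secglue}. The volume form is $\mathfrak m\rho\,dr\,d\theta\,dz$ with
$\mathfrak m=(1+\rho|z|^2)^{-1/2}$, and
$$\mathfrak m^{1/2}\Delta\,\mathfrak m^{-1/2}
=\rho^{-1}(\partial_r^2+\partial_\theta^2)+|z|^2\partial_\theta^2+\Delta_z+\mathcal V .$$
Here $\mathcal V$ is a function, bounded independently of the choice of the $h_n$.

We work on the $n$th band and omit the index $n$. Constants may depend on $n$, but not on $h$. Let
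$\chi_1(z)$ be a cutoff equal to $1$ near $0$ and supported in $|z|<1$, and set
$$v=\mathfrak m^{-1/2}\chi(x)\chi_1(z)\sum_{|j|\leq J}
\e^{ik_j\theta-it(\E_j+(d-2)k_j)}\,\psi_j(x)\,k_j^{\frac{d-2}4}\e^{-k_j|z|^2/2}.$$
The Gaussian is an eigenfunction of $-\Delta_z+k_j^2|z|^2$ with eigenvalue $(d-2)k_j$. By
Proposition \ref{proplin}(a), Lemma \ref{lemends} and orthogonality in $\theta$,
$$\|v\|_{L^2}\sim J^{1/2},\qquad \|v\|_{H^2}\lesssim h^{-2}J^{1/2},\qquad
\|(i\partial_t+\Delta)v\|_{L^2}\lesssim J^{1/2}.$$
With $f=v(0)$, we deduce that $\|\e^{it\Delta}f-v(t)\|_{L^2}\lesssim h^\eta J^{1/2}$ for
$0\leq t\leq h^\eta$.

The phases in $v$ are affine in $j$. On the set
$$\Omega_t=\big\{x\in I_h,\ |z|\leq h^{1/2},\
|m\theta-t(2m^2h^{-1}+(d-2)m)|\leq J^{-1}\big\}$$
they all lie within distance $1$ of the phase with $j=0$. Proposition \ref{proplin}(c) then gives
$|v|\gtrsim Jh^{-(d-1)/4}L^{-1/2}$ on $\Omega_t$. This set has volume
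$\sim h^{(d-1)/2}J^{-1}=h^{d/2-2\eta}$. Hence, for $h$ small and $0\leq t\leq h^\eta$,
$$\|\e^{it\Delta}f\|_{L^2(\Omega_t)}\gtrsim L^{-1/2}\|f\|_{L^2}.$$
We apply H\"older's inequality on $\Omega_t$, use $\frac d2(\frac12-\frac1q)=\frac1p$, and
integrate over $0\leq t\leq h^\eta$. This gives
$$\|\e^{it\Delta}f\|_{L^p([0,1];L^q)}\gtrsim L^{-1/2}h^{-\frac1p+\frac32\eta}\|f\|_{L^2}.$$
On the other hand, $\|f\|_{H^s}\lesssim h^{-s}\|f\|_{L^2}$ for $0\leq s\leq2$. The constants do not
depend on $p,q,s$. So, if $h_n$ was taken small enough in Section \ref{secglue},
$$\|\e^{it\Delta}f_n\|_{L^p([0,1];L^q)}\geq h_n^{s-\frac1p+2\eta_n}\|f_n\|_{H^s}.$$
For $0\leq s<\frac1p$ the factor on the right tends to infinity with $n$. Thus \eqref{stri} fails
for these $s$, and a fortiori for $s<0$.
\end{proof}

\end{document}
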